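\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\bk{{\bf k}}\def\bq{{\bf q}}\def\bP{{\bf P}}
\def\WW{\mathbb W}\def\ZZ{\mathbb Z}\def\RR{\mathbb R}\def\EE{\mathbb E}
\def\cK{\mathcal K}\def\cX{\mathcal X}\def\cT{\mathcal T}\def\cB{\mathcal B}\def\cN{\mathcal N}
\def\rp{{\rm p}}\def\rmm{{\rm m}}\def\rd{{\rm d}}
\def\sV{\mathsf V}\def\sk{\mathsf k}\def\sq{\mathsf q}

\title{\bf The Leading Instability of the Honeycomb Hubbard Model at van Hove Filling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the leading weak-coupling instability of the repulsive Hubbard model on the honeycomb lattice, with the renormalized Fermi surface held at van Hove filling. It is a spin density wave, and not the $d$-wave superconductivity predicted by the three-patch renormalization group.

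The proof has two parts. We first construct the model for $T\ge\exp(-2\pi\tau/\sqrt U)$, for every $\tau$ below a critical constant $\tau_c$, and show that the rescaled susceptibilities converge as $U\to0$ to the solution of a closed system of parquet equations in two logarithmic variables. We then analyse this system. We prove that $1.37<\tau_c<1.51$, and that the limiting spin susceptibility has a simple pole at $\tau_c$, where the pairing and charge susceptibilities remain bounded.
\end{abstract}

\section{Introduction}

At filling $5/8$ the Fermi level of graphene passes through the three saddle points of the conduction band, and the Fermi surface of the nearest-neighbour model is a net of exact triangles. Dopings of this size have been reached in the laboratory \cite{McC}. Because of the van Hove singularities and of the nesting, the particle-particle and particle-hole bubbles both grow like $\log^2T$. Superconductivity and density waves therefore compete when $U\log^2T$ is of order one, and the basic question about the model is which of them wins.

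Nandkishore, Levitov and Chubukov \cite{NLC} studied this question with a renormalization group for four coupling constants attached to the three saddle points. They concluded that for weak repulsion the leading instability is always $d$-wave pairing, even at perfect nesting, and that it produces a chiral $d+id$ superconductor. A spin density wave was found instead by mean-field and random-phase calculations \cite{Li,Mak}, which leave out the competition, and by numerical work at the intermediate coupling $U=3.6$ \cite{Wang}.

On the rigorous side, Giuliani and Mastropietro \cite{GM} constructed the half-filled model. Rivasseau and Wang \cite{RW} constructed the model at van Hove filling, with a counter-term that fixes the Fermi surface, when $|U|\log^2T$ is smaller than a small constant, and showed that it violates Salmhofer's Fermi liquid criterion. The half-filled square lattice had been treated in the same regime in \cite{Riv,AMR}. These constructions, like those of \cite{DR,BGM} for regular Fermi surfaces, stop while the interaction is still a small correction to every susceptibility. They cannot tell which instability comes first.

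In this paper we answer the question in the setting of \cite{RW}. We continue the construction up to the first instability on the scale $U\log^2T$, compute the exact limit of the susceptibilities in this whole range, and prove that the instability is magnetic. In particular the prediction of \cite{NLC} fails at perfect nesting.

The reason is geometric. Near a saddle point the energy is the product of two components of the momentum, so a momentum has two logarithmic scales. A bubble renormalizes a scattering process only if it is harder in both. This is a partial order, in which two different points of equal energy are not comparable. The patch equations replace it by the total order of the energies, and so overestimate the influence of one channel on another. Parquet equations with two logarithmic variables were introduced, without proof, by Dzyaloshinskii and Yakovenko \cite{DY} for the square lattice. Irkhin, Katanin and Katsnelson \cite{IKK} stressed that such equations do not reduce to differential equations.

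We use sectors and slices adapted from \cite{Riv,RW}, the fermionic tree expansion, and a Wick-ordered flow as in \cite{Sal,FKT}. The main difficulty is that the tree expansion needs the $L^1$ norm of the quartic vertex in direct space. The screening that keeps the flow finite is visible only in momentum space, and a direct $L^1$ estimate blows up too early. We overcome this by a nonlinear version of Wiener's lemma, Proposition \ref{wiener}: the one-loop flow stays bounded in $L^1$ as long as it stays bounded pointwise.

\section{The Model and Main results}

\subsection{The honeycomb lattice and the Fermi surface}

The unit cells form the torus $\Lambda=(\ZZ/\ell\ZZ)^2$, with $\ell$ even, and each has two sites. Momenta are written $\bk=(k^1,k^2)$ modulo $2\pi$, and $k^3=-k^1-k^2$. With hopping and chemical potential equal to $1$, the band matrix is
\[
h(\bk)=-\begin{pmatrix}1&\overline{\Omega(\bk)}\\ \Omega(\bk)&1\end{pmatrix},\qquad
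\Omega=1+e^{ik^1}+e^{-ik^2},\qquad |\Omega|^2=1+8\prod_{a=1}^3\cos\frac{k^a}2 .
\]
The upper band is $e=|\Omega|-1$. It vanishes on the three lines $k^a=\pi$. The van Hove point $M_c$ has $k^c=0$ and its two other coordinates equal to $\pi$. For $\{a,b,c\}=\{1,2,3\}$,
\begin{equation}\label{saddle}
e(M_c+\bq)=-q^aq^b\,(1+O(|\bq|^2)).
\end{equation}
Let $\varphi(\bk)\in\mathbb C^2$ be smooth, equal to the Bloch vector $(1,-\Omega/|\Omega|)/\sqrt2$ for $|e|\le1/2$, and zero for $|e|\ge3/4$. Then $\varphi(M_c)=(1,\pm1)/\sqrt2$.

\subsection{The interaction and the susceptibilities}

For $U>0$ the Hamiltonian is
\begin{equation}\label{ham}
H=\sum_{\bk,\varsigma}a^*_{\bk\varsigma}\big[h(\bk)+\nu(\bk)\varphi(\bk)\varphi(\bk)^*\big]a_{\bk\varsigma}
+U\sum_{x\in\Lambda}\sum_{i=1,2}n_{xi\uparrow}n_{xi\downarrow}.
\end{equation}
As in \cite{FST,RW}, the real counter-term $\nu$ serves to keep the interacting Fermi surface in place. Let $\beta=1/T$ and $k=(k^0,\bk)$, where $k^0$ is a Matsubara frequency. We write $\int dk=(\beta|\Lambda|)^{-1}\sum_k$. Let $S(k)$ be the upper-band component of the two-point Schwinger function. For $U=\nu=0$ it equals
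\[
C(k)=(-ik^0+e(\bk))^{-1}.
\]

Fix $Q\in\{0,M_1,M_2,M_3\}$ and a $2\times2$ matrix $o(\bk)$ of trigonometric polynomials. The pairing, magnetic and density observables are
\[
O^\rp=\sum_\bk a^*_{\bk\uparrow}o(\bk)a^*_{Q-\bk,\downarrow},\quad
O^\rmm=\sum_\bk a^*_{\bk\uparrow}o(\bk)a_{\bk-Q,\downarrow},\quad
O^\rd=\frac1{\sqrt2}\sum_{\bk,\varsigma} a^*_{\bk\varsigma}o(\bk)a_{\bk-Q,\varsigma}.
\]
They include singlet and triplet pairs of any symmetry, and site, bond and current orders. The susceptibility of $O$ is
\[
\chi_O=\frac1{|\Lambda|}\int_0^\beta\big(\langle e^{tH}O^*e^{-tH}O\rangle-|\langle O\rangle|^2\big)\,dt .
\]
The symbol $\bullet$ stands for one of the channels $\rp,\rmm,\rd$. The \emph{transfer} of a pair $(k,k')$ is $k+k'$ in the channel $\rp$, and $k-k'$ in the other two. The form factor of $O$ is $J_O(\bk,\bk')=\varphi(\bk)^*o(\bk)\varphi(\bk')$ on pairs of transfer $Q$, and zero otherwise. In the channel $\rp$ the vector $\varphi(\bk')$ is conjugated.

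\subsection{The limiting equations}

Let $\WW=\{(u,v):0\le v\le u\}$ with Lebesgue measure, and $\WW_\tau=\WW\cap\{u+v\le\tau\}$. Each channel has a space $\cX^\bullet$ made of six copies of $\WW$. A copy carries a \emph{label} $\alpha$, which is a pair of van Hove points, and a \emph{type} $a\in\{1,2,3\}$:
\begin{itemize}
\item in $\cX^\rp$ the label is $cc$, and $a\ne c$;
\item in $\cX^\rmm=\cX^\rd$ the label is $bc$ with $b\ne c$, and $a$ is the third index.
\end{itemize}
A point $(u,v)$ of type $a$ has coordinates $y\in\RR_+^4$: $y^0=u+v$, $y^a=u$, and the other two equal $v$. Inequalities and the minimum $\wedge$ are taken coordinatewise. For $z\in\RR^4_+$ put $z|_a=(z^a,\min(z^1,z^2,z^3))\in\WW$.

The unknowns are three real functions $\sigma,\rho,\varpi$ on $\WW$. Put
\[
X=\varpi+\rho-\sigma,\qquad Y=3\sigma-\rho,\qquad Z=3\sigma+\rho-\varpi .
\]
For $\{a,b,c\}=\{1,2,3\}$ the irreducible vertices are
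\begin{equation}\label{table}
\begin{aligned}
I^\rp(cc;cc;z)&=-1,&I^\rp(bb;cc;z)&=-1-Y(z|_a),\\
I^\rmm(bc;bc;z)&=1,&I^\rmm(bc;cb;z)&=1-X(z|_a),\\
I^\rd(bc;bc;z)&=-1,&I^\rd(bc;cb;z)&=-1-Z(z|_a).
\end{aligned}
\end{equation}
Entries between labels of different transfer are zero. Let $\cK^\bullet$ be the symmetric operator on $\cX^\bullet$ with kernel $I^\bullet(\alpha;\alpha';y\wedge y')$. Its restrictions to $\{y\le p\}$ and to $\{y^0\le\tau\}$ are $\cK^\bullet_p$ and $\cK_\tau^\bullet$. With $I^\bullet_\alpha(\alpha',y)=I^\bullet(\alpha;\alpha';y)$, the sum of the ladders is
\begin{equation}\label{ladder}
\Phi^\bullet(\alpha;\alpha';p)=\langle I^\bullet_\alpha,(1-\cK^\bullet_p)^{-1}I^\bullet_{\alpha'}\rangle .
\end{equation}
The \emph{parquet equations} require that, for $x\in\WW$ and $p$ its coordinates in type $a$,
\begin{equation}\label{parquet}
\varpi(x)=\Phi^\rp(bb;cc;p),\qquad2\sigma(x)=\Phi^\rmm(bc;cb;p),\qquad2\rho(x)=\Phi^\rd(bc;cb;p).
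\end{equation}
They contain no parameter.

\subsection{The main results}

\begin{theorem}[The leading instability]\label{thA}
There is $\tau_c\in(1.37,\,1.51)$ such that \eqref{parquet} has a unique continuous solution on $\WW_{\tau_c}$, and the following hold.
\begin{itemize}
\item[(a)] $\cK_\tau^\rp\le0.93$ and $\cK_\tau^\rd\le0.38$ for all $\tau\le\tau_c$.
\item[(b)] $\cK^\rmm_\tau<1$ for $\tau<\tau_c$, and $(\tau_c-\tau)\langle1,(1-\cK_\tau^\rmm)^{-1}1\rangle$ has a finite positive limit as $\tau\uparrow\tau_c$.
\end{itemize}
\end{theorem}

\begin{theorem}[Construction up to the instability]\label{thB}
Let $\tau_1<\tau_c$. There are $U_0,K>0$ such that, whenever
\[
0<U\le U_0,\qquad 2\le\beta\le\ell,\qquad \tau:=\frac{\sqrt U}{2\pi}\ln\beta\le\tau_1,
\]
there is a real counter-term $\nu$, whose kernel has $\ell^1$ norm at most $KU$, with the following properties.
\begin{itemize}
\item[(a)] $|S(k)/C(k)-1|\le K\sqrt U$ for $|k^0|,|e(\bk)|\le1/16$.
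\item[(b)] For every observable $O$ of the channel $\bullet$, as $U\to0$ and uniformly in $\beta$ and $\ell$,
\[
U\chi_O=2\langle J_O,(1-\cK^\bullet_\tau)^{-1}J_O\rangle+o(1).
\]
Here $J_O$ is the function on $\cX^\bullet$ obtained by evaluating the form factor at the labels.
\end{itemize}
\end{theorem}

Part (a) is the renormalization condition. It fixes the Fermi surface to an accuracy much finer than the temperature. Write $\bar\chi_O(\tau)$ for the limit in (b).

\begin{corollary}
As $\tau\uparrow\tau_c$, $\bar\chi_O(\tau)$ stays bounded for every pairing and every density observable, in particular for $d+id$ pairing. For the spin density wave $O=\sum_xe^{iM_a\cdot x}a^*_{x1\uparrow}a_{x1\downarrow}$,
\[
\bar\chi_O(\tau)=\tfrac16\langle1,(1-\cK^\rmm_\tau)^{-1}1\rangle\sim\frac{\rm const}{\tau_c-\tau}.
\]
\end{corollary}

\begin{remark}
Instability means here the divergence of a limiting susceptibility, on the scale $T=\exp(-2\pi\tau_c/\sqrt U)$. We do not prove long-range order. As in \cite{RW}, the counter-term may depend on the temperature; we also let it depend on $\ell$.
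\end{remark}

Sections 3--5 prove Theorem \ref{thB}, assuming Theorem \ref{thA}. Section 6 is independent of them and proves Theorem \ref{thA}. We put $L=U^{-1/2}$. Constants $K$ may depend on $\tau_1$ and $O$, but not on $U,\beta,\ell$.

\section{The Multi-scale Analysis}

\subsection{The Berezin integrals}

For an even Grassmann polynomial with antisymmetric kernels $V_m$, let $\|V\|_h=\sum_{m\ge2}h^m\|V_m\|_1$. Here $\|\cdot\|_1$ is the $L^1$ norm with the first point fixed, maximized over that point. A covariance $G$ has decay constant $\alpha=\|G\|_1$. It has determinant constant $\gamma$ if $|\det(\langle v_i,w_j\rangle G(\xi_i,\xi'_j))_{i,j\le n}|\le\gamma^{2n}$ for all points and all unit vectors $v_i,w_j$. We use the standard tree bound.

\begin{proposition}[\cite{GK,Le,SW,PS}]\label{tree}
The truncated expectations with covariance $G$ satisfy, with an absolute constant $K$,
\[
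\frac1{n!}\|\mathcal E^T(V_1,\dots,V_n)\|_h\le(K\alpha\gamma^{-2})^{n-1}\prod_i\|V_i\|_{h+K\gamma}.
\]
\end{proposition}

The tree formula behind it gives two further facts. The constant term obeys the same bound, multiplied by the measure of the set of points on which $G$ lives. Also, the time diameter of a term is at most the sum of the diameters of its vertices and tree lines. So a factor of diameter can be inserted on the left, if on the right one sums over its insertion in one vertex or in one factor $\alpha$.

Let $\theta$ be smooth, even, nonincreasing on $\RR_+$, equal to $1$ on $[-1,1]$ and to $0$ outside $(-2,2)$. Let $f,f',f''$ be the cutoffs $\theta(nk^0)\theta(ne(\bk))$ with $n=16,8,4$. Add to $H$ the sources $-\zeta O-\zeta'O^*$.

The ultraviolet covariance $(-ik^0+h)^{-1}-fC\varphi\varphi^*$ is integrable in direct space with the weight $1+|t|$ and has a finite determinant constant, both uniformly in $\beta,\ell$. The determinant bound is that of \cite{PS} for each band of the full covariance, and Gram's inequality for $fC$. By Proposition \ref{tree} we can integrate it out when $U,\nu,\zeta,\zeta'$ are small, independently of $\beta$. This gives
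\begin{equation}\label{berezin}
{\rm Tr}\,e^{-\beta(H-\zeta O-\zeta'O^*)}={\rm const}\int d\mu_{fC}(\psi)\,e^{-V^{uv}(\psi)},
\end{equation}
since both sides are analytic with the same Taylor series. If $f(k)=1$, then $S(k)$ is the two-point function of this integral. It involves finitely many Grassmann variables, so all later changes of variables are exact identities.

\subsection{Sectors and decay of the propagators}

Let $N=\lceil\log_2\beta\rceil\le KL$. Put $\theta_{j,n}(t)=\theta(2^jt)-\theta(2^{j+1}t)$ for $0\le j<n$, and $\theta_{n,n}(t)=\theta(2^nt)$. A \emph{sector} is a triple $s\in\{0,\dots,N\}^3$ such that
\[
\theta_s(\bk)=\prod_a\theta_{s^a,N}(\sin k^a)
\]
is not identically zero. Since $|\sin(t+t')|\le|\sin t|+|\sin t'|$, the two smallest $s^a$ differ by at most a constant. We put $|s|=\max s^a+\min s^a$. There are at most $K(1+n)$ sectors with $|s|=n$. The enlarged cutoff of a sector is $\tilde f_s=f''\prod_a\sum_{|j-s^a|\le1}\theta_{j,N}(\sin k^a)$.

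An \emph{atom} is a pair $\omega=(j,s)$ with $0\le j\le\min(|s|,N)$. Its propagator, depth and scale are
\[
C_\omega=fC\,\theta_s\,\theta_{j,\min(|s|,N)}(k^0),\qquad d(\omega)=\frac{|s|-j}2,\qquad r(\omega)=\Big\lfloor\frac{|s|+j}2\Big\rfloor .
\]
Thus $r(\omega)\le|s|$, and there are at most $KL$ scales. We write $C_r,C_{\ge r},C_{>r}$ for the sums over the corresponding atoms.

Call a pair $a\ne b$ \emph{adapted} to $s$ if $s^a$ or $s^b$ is maximal. Then $|s|=s^a+s^b+O(1)$. Any two sectors have a common adapted pair.

\begin{lemma}\label{decay}
Let $(t,x_a,x_b)$ be dual to adapted coordinates $(k^0,k^a,k^b)$. Then
\begin{equation}\label{dec}
|C_\omega(t,x)|\le K2^{-|s|}\big(1+2^{-j}|t|+2^{-s^a}|x_a|+2^{-s^b}|x_b|\big)^{-10}.
\end{equation}
With $\kappa(\omega,\omega')=2^{-d(\omega)-d(\omega')-|\omega-\omega'|/K}$,
\begin{gather}
\sup_P\int dq\,|C_\omega(q)C_{\omega'}(P\pm q)|+\sup_{\xi'}\int d\xi\,|C_\omega(\xi)C_{\omega'}(\xi'\pm\xi)|\le K\kappa(\omega,\omega'),\label{overlap}\\
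\sum_{r(\omega)=r}\sum_{\omega'}\kappa(\omega,\omega')\le K(1+r).\label{sumk}
\end{gather}
\end{lemma}

\begin{proof}
We may multiply $C$ by $1-\theta(2^Nk^0)$, which equals $1$ at the Matsubara frequencies. At most two of the factors $\cos(k^a/2)$ are small, and $2|\cos(k^a/2)|\ge|\sin k^a|$. Hence $|e|+2^{-N}\ge2^{-|s|}/K$ on the sector, and $|C_\omega|\le K2^j$. By the product formula for $|\Omega|^2$,
\[
|\partial_a^n\partial_b^{n'}e|\le K_{n,n'}2^{ns^a+n's^b}(|e|+2^{-N}).
\]
So $C_\omega$ is $2^j$ times a sum of at most four smooth bumps, on boxes of sides $2^{-j},2^{-s^a},2^{-s^b}$. The same holds for enlarged cutoffs. As $\ell\ge\beta$, the sides are at least a constant times the lattice spacings. Summation by parts gives \eqref{dec}.

In common adapted coordinates the two integrals in \eqref{overlap} factorize. Each is at most
\[
K2^{-d(\omega)-d(\omega')-(|j-j'|+|s^a-s'^a|+|s^b-s'^b|)/2}.
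\]
Finally \eqref{sumk} follows from the count of the sectors.
\end{proof}

\subsection{The sector counting lemma}

Four sectors are \emph{compatible} if their enlarged supports allow conservation of momentum. In that case, for each $a$, the minimum of $s^a_1,\dots,s^a_4$ is attained twice, up to a constant. Put
\[
a_r(s)=2^{-(r-|s|)_+/8},\qquad w_r(s)=2^{-(|s|-r)_+/8}.
\]

\begin{lemma}\label{count}
Fix at least one of four sectors. Sum over the compatible values of the others, with a weight $a_r$ for each of the four and a weight $w_r$ for each summed one. The result is at most $K(1+r)$.
\end{lemma}

\begin{proof}
Suppose that $|s_i|\ge r-n$ for all $i$, and that $|s_i|\le r+n$ for the summed sectors. It is enough to show that there are at most $K(1+n)^K(1+r)$ choices. Any one coordinate of a summed sector determines it up to $K(1+n)$ choices.

For each $a$ join two legs at which $s^a$ is minimal up to a constant. If two different pairs are joined, the graph on the four legs has at most two components. The sectors in a component that contains a fixed leg are determined up to $K(1+n)^K$ choices. The other component costs one more factor $1+r$.

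If the same pair is joined three times, one of its sectors satisfies $s_i\le s_{i'}+K$ for all $i'$. Since $|s_i|\ge r-n$, every summed sector is within $K(1+n)$ of $s_i$. Again only one of them is free.
\end{proof}

\section{The One-loop Flow}

A spin-invariant quartic term has the form $\frac12\sum_{\varsigma,\varsigma'}\int V(1234)\bar\psi_{1\varsigma}\bar\psi_{2\varsigma'}\psi_{4\varsigma'}\psi_{3\varsigma}$, with $k_1+k_2=k_3+k_4$. In each channel it defines a kernel between pairs of equal transfer:
\[
V^\rp(12;34)=-V(1234),\quad V^\rmm(14;32)=V(1234),\quad V^\rd(13;42)=V(1243)-2V(1234).
\]
Conversely, three such kernels $\Phi^\bullet$ define the vertex
\[
[\Phi](1234)=-\Phi^\rp(12;34)+\Phi^\rmm(14;32)+\tfrac12(\Phi^\rmm-\Phi^\rd)(13;42).
\]
The bubble of scale $r$ is
\[
\Pi^\bullet_r(q,q')=\pm\big(C_{\ge r}(q)C_{\ge r}(q')-C_{>r}(q)C_{>r}(q')\big),
\]
with the sign $+$ only in the channel $\rp$. The five one-loop graphs add up to $\cB_r(V)=[V^\bullet\Pi_r^\bullet V^\bullet]$; this is the usual formula \cite{SH}. The one-loop flow is
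\begin{equation}\label{flow}
W_{r+1}=W_r+\cB_r(W_r),\qquad W_0=U\sum_{i=1,2}\overline{\varphi_i(\bk_1)\varphi_i(\bk_2)}\varphi_i(\bk_3)\varphi_i(\bk_4).
\end{equation}
For the sources, at transfer $(0,Q)$, we put $J_0=J_O$, $J'_0=\overline{J_O}$ and
\begin{equation}\label{sflow}
J_{r+1}=J_r+W_r^\bullet\Pi_r^\bullet J_r,\qquad J'_{r+1}=J'_r+J'_r\Pi_r^\bullet W_r^\bullet,\qquad\chi^{(1)}=\sum_rJ'_r\Pi^\bullet_rJ_r .
\end{equation}
All these functions vanish unless every leg has $|e|\le3/4$.

\subsection{The limit of the bubbles}

Let $\varepsilon=\sqrt U/2\pi$ and $t_r=\varepsilon r\ln2$. The logarithmic coordinates of a fermionic or bosonic momentum are
\[
x^0(k)=\min\Big(\tau,\varepsilon\ln^+\frac1{|k^0|}\Big),\qquad x^a(k)=\min\Big(\tau,\varepsilon\ln\frac1{|\sin k^a|}\Big).
\]
They satisfy
\begin{equation}\label{ultra}
x(k\pm k')\ge x(k)\wedge x(k')-\varepsilon .
\end{equation}
Consequently, if $x^i(k)$ and $x^i(k')$ have different limits as $U\to0$, then $x^i(k\pm k')$ tends to the smaller one.

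We prove uniform statements by taking an arbitrary sequence of parameters with $U\to0$, and passing to a subsequence along which $\tau$, the external spatial momenta and their logarithmic coordinates converge. For a transfer $P$, let $\mathsf m$ be the image of $\frac U2\Pi^\bullet_r(q,q')\,dq$, summed over $r$, under the map
\[
(r,q)\mapsto(t_r,x(q),x(q'),\bq,\bq').
\]
A copy of $\WW$ with any type and any label is embedded in the target space by $t=y^0$, $x(q)=x(q')=y$, with $(\bq,\bq')$ equal to the label.

\begin{lemma}\label{bubble}
Suppose $x(P)\to p$.
\begin{itemize}
\item[(a)] Every limit point of $|\mathsf m|$ is carried by the part $y\le p$ of these copies of $\WW$, and has bounded density.
\item[(b)] $\mathsf m$ converges weakly to Lebesgue measure on the part $y\le p$ of the copies in $\cX^\bullet$ whose transfer is $\lim\bP$.
\end{itemize}
\end{lemma}

\begin{proof}
A pair of atoms has mass at most $KU\kappa(\omega,\omega')$. The pairs with $d(\omega)+d(\omega')+|\omega-\omega'|>n$ have total mass $O(2^{-n/K})$. So do the frequencies $|q^0|<2^{-j-n}$. For fixed $n$, the remaining atoms have $|s|\le N+2n$, and those with $\min s^a\le n$ have mass $o(1)$. On the others the image is close to one of the embedded copies. The atoms over a square of side $\delta$ in $\WW$ have mass at most $KU(1+\delta/\varepsilon)^2$. With \eqref{ultra}, this proves (a).

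By (a), it suffices to prove (b) for test functions of the spatial momenta alone, supported where $0<v<u$ and $y^i<p^i$ for all $i$. There $\bq=M_c+\mathbf l$ and $\bq'=M_{c'}\pm\mathbf l'$, with $l'^i/l^i\to1$ for each $i$. Moreover $|e(\bq)|$ and $|e(\bq')|$ are much larger than $T$ and $|P^0|$.

Sum over $r$ and then over $q^0$. The result is $(1+o(1))/(|e(\bq)|+|e(\bq')|)$ if the two energies have the same sign in the channel $\rp$, or opposite signs in the other channels. Otherwise it is $o(e^{(u+v)/\varepsilon})$. Let $a$ be the type. If $c$ or $c'$ equals $a$, one energy is of order $e^{-2v/\varepsilon}$, and the result is again $o(e^{(u+v)/\varepsilon})$. In the other cases \eqref{saddle} gives $e(\bq')\sim e(\bq)$ if $c'=c$, and $e(\bq')\sim-e(\bq)$ if $c'\ne c$. This selects the copies in $\cX^\bullet$.

The lattice sums converge to integrals because $u<\tau$ and $\ell\ge\beta$. Adding the four quadrants, we obtain
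\[
\frac U2\cdot\frac4{(2\pi)^2}\cdot\frac{dl^a\,dl^b}{2l^al^b}=du\,dv .\qedhere
\]
\end{proof}

\subsection{The limit of the flow}

We need one identity. Let $\cK$ be a continuous symmetric kernel, and let $p\wedge t$ be $p$ with $p^0$ replaced by $\min(p^0,t)$. Let $\Gamma_t=j+\int_{y'\le p\wedge t}\cK(\cdot,y')\Gamma_t(y')dy'$, and define $\Gamma'_t$ from $j'$ in the same way. By symmetry, $\int j\,(1-\cK_{p\wedge t})^{-1}j'$ increases between $t$ and $t'$ by the integral of $\Gamma_t\Gamma'_{t'}$ over $t<y^0\le t'$, $y\le p$. Hence
\begin{equation}\label{krein}
\int j\,(1-\cK_{p\wedge t})^{-1}j'=\int_{y\le p\wedge t}\Gamma_{y^0}(y)\Gamma'_{y^0}(y)\,dy .
\end{equation}

\begin{proposition}\label{limit}
For small $U$ we have $|W_r|\le KU$ at all scales and momenta. Moreover $U\chi^{(1)}=2\langle J_O,(1-\cK_\tau^\bullet)^{-1}J_O\rangle+o(1)$.
\end{proposition}

\begin{proof}
\emph{An approximate solution.} Put $\sV_0=2W_0/U$. It equals $1$ at any four van Hove points that conserve momentum, since these are equal in pairs. By Theorem \ref{thA}, the ladders $\Phi^\bullet(\alpha;\alpha';z)$ are bounded and continuous for $z^0\le\tau_1$. Set them to zero for labels that do not occur in $\cX^\bullet$.

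For labels of equal transfer, the part of $\sV_0+[\Phi(z)]$ that is irreducible in each channel is
\begin{align*}
I^\rp(12;34)&=-1-\Phi^\rmm(14;32)-\tfrac12(\Phi^\rmm-\Phi^\rd)(13;42),\\
I^\rmm(14;32)&=1-\Phi^\rp(12;34)+\tfrac12(\Phi^\rmm-\Phi^\rd)(13;42),\\
I^\rd(13;42)&=-1+2\Phi^\rp(12;34)-\Phi^\rp(12;43)-\tfrac12(3\Phi^\rmm+\Phi^\rd)(14;32).
\end{align*}
By \eqref{parquet}, this agrees with \eqref{table} at every $z$ used in $\cK^\bullet$ and $I^\bullet_\alpha$. Let $R^\bullet(\alpha;\alpha';z)$ be the right side without its constant term, for general $z$.

For a pair $\sk=(k,k')$, let $\alpha(\sk)$ be the pair of nearest van Hove points. Define a function on $\cX^\bullet$ by
\[
j_\sk(\alpha,y)=\sV_0^\bullet(\sk;\alpha)+R^\bullet(\alpha(\sk);\alpha;x(k)\wedge y).
\]
Define $j'_\sk$ in the same way with $\sk$ on the right. For pairs of transfer $P$ put
\[
\Psi_t^\bullet(\sk;\sk')=\int j_\sk\,(1-\cK^\bullet_{x(P)\wedge t})^{-1}j'_{\sk'},\qquad\sV_t=\sV_0+[\Psi_t].
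\]
The integral is over the copies whose transfer is the point of $\pi\ZZ^2$ nearest to $\bP$. These functions are uniformly bounded, because $x^0(P)\le\tau_1$.

\emph{The defect.} We claim that, uniformly in $r$ and in the momenta,
\begin{equation}\label{defect}
\Psi^\bullet_{t_r}=\frac U2\sum_{r'<r}\sV^\bullet_{t_{r'}}\Pi^\bullet_{r'}\sV^\bullet_{t_{r'}}+o(1).
\end{equation}
Take a convergent sequence with $x(P)\to p$ and $x(k)\to\bar x$. If a spatial coordinate of $p$ vanishes, both sides tend to zero. Otherwise $\bP$ tends to a point of $\pi\ZZ^2$.

Let an internal pair $\sq$ converge to a point $(\alpha,y)$ with $y\le p$, and let $t\to y^0$. Outside a null set, $y^i\ne\bar x^i$ for all $i$, and likewise for the other leg of $\sk$. By \eqref{ultra}, the two crossed transfers of $\sV_t^\bullet(\sk;\sq)$ then have coordinates tending to $z=\bar x\wedge y$, and all four legs have limiting coordinates at least $z$.

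If a spatial coordinate of $z$ vanishes, the crossed terms tend to $0=R^\bullet(z)$. Otherwise all four legs tend to van Hove points. On $\{y'\le z\}$ the functions $j,j'$ of the crossed channels then tend to the functions $I_\alpha$ of \eqref{ladder}. So the crossed terms tend to $R^\bullet(\alpha(\sk);\alpha;z)$ in this case too. Together with $\sV_0$ they give $j_\sk(\alpha,y)$.

In the direct term, $j'_\sq$ tends to the kernel $\cK^\bullet(\cdot\,;\alpha,y)$ if $(\alpha,y)\in\cX^\bullet$. Therefore $\sV^\bullet_t(\sk;\sq)\to\Gamma_{y^0}(\alpha,y)$, with $j=\lim j_\sk$. On the copies of $\WW$ outside $\cX^\bullet$ the same argument gives convergence to some continuous function. The second vertex is treated in the same way. The exceptional set is negligible by Lemma \ref{bubble}(a). Now \eqref{defect} follows from Lemma \ref{bubble}(b) and \eqref{krein}.

\emph{Conclusion.} By \eqref{overlap} and \eqref{sumk}, $U\int|\Pi^\bullet_r|\le K/L$, and there are at most $KL$ scales. Gronwall's inequality and \eqref{defect} give
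\[
\sup|2W_r/U-\sV_{t_r}|\to0 .
\]
For the sources, replace $j'_{\sk'}$ by $J_O$ and take $p=(\tau,\tau,\tau,\tau)$. The same argument shows that $J_r(\sk)=J_O(\sk)+\int j_\sk(1-\cK_{p\wedge t_r})^{-1}J_O+o(1)$, and similarly for $J'_r$. One more use of Lemma \ref{bubble} and \eqref{krein} gives the limit of $U\chi^{(1)}$.
\end{proof}

\subsection{The bound in direct space}

\begin{proposition}\label{wiener}
For small $U$, the kernel of $W_r\prod_{i=1}^4f''(k_i)$ has $L^1$ norm at most $KU$.
\end{proposition}

\begin{proof}
\emph{A family of norms.} Let $F$ be a function of finitely many variables, each in $\ZZ$ or $\ZZ/\ell\ZZ$. For a set $S$ of variables let $\Delta_h^S$ be the product of the differences of step $h_i$ in the variables $i\in S$. Put
\[
\cN_S(F)=\sum_h\prod_{i\in S}h_i^{-1/2}\Big\|\sup_{z_i,\,i\notin S}|\Delta_h^SF|\Big\|_{\ell^2(z_i,\,i\in S)},\qquad\cN_n=\max_{|S|=n}\cN_S .
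\]
Each $h_i$ runs over the powers of two, up to $\ell$ for a cyclic variable. Thus $\cN_0$ is the supremum norm. We use four properties.

(i) If $F$ has finite support, its Fourier transform has $L^1$ norm at most $K\sum_n\cN_n(F)$. This is Bernstein's argument for absolutely convergent Fourier series \cite{Kat}. Consider the dual points whose coordinates vanish outside $S$ and have modulus in $(\pi/2h_i,\pi/h_i]$ for $i\in S$. There the multiplier of $\Delta^S_h$ has modulus at least $1$. By the Cauchy--Schwarz inequality and Parseval's identity, they contribute at most a constant times the term $h$ of $\cN_S$.

(ii) $\cN_n(FF')\le K\sum_{n'\le n}\cN_{n'}(F)\cN_{n-n'}(F')$, by Leibniz' rule.

(iii) If $\Theta$ is smooth and compactly supported on $\mathbb C$, then for $n\ge1$
\[
\cN_n(\Theta\circ F)\le K\cN_n(F)+K\big(1+\max_{1\le n'<n}\cN_{n'}(F)\big)^n .
\]
Indeed, let $F_\lambda$, $\lambda\in[0,1]^S$, be the multilinear interpolation of the values of $F$ that enter $\Delta_h^SF$. Then $\Delta^S_h(\Theta\circ F)=\int\partial_\lambda^S\Theta(F_\lambda)\,d\lambda$. By the chain rule this is bounded by a sum, over the partitions of $S$ into blocks $S'$, of products of translates of $|\Delta_h^{S'}F|$.

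(iv) If each variable of $F$ is replaced by a constant, or by a constant plus or minus one new variable, then $\cN_n$ grows by at most a factor $K$. Indeed, a difference in a new variable telescopes into a sum of translated differences in single old variables.

In (ii)--(iv) the bounds hold term by term in $h$, and do not depend on the translations.

\emph{The lifted flow.} Regard the four legs and the three transfers of a vertex as seven independent momenta. Regard also the four coordinates $k^0,\dots,k^3$ of each as independent. In lattice units this gives $28$ variables, and the physical configurations form a coset of a subgroup.

We extend $\cB_r$ to functions of these variables. Expand $\Pi_r$ in pairs of atoms with $r(\omega)\ge r(\omega')=r$, and integrate over the momentum $q$ of $\omega$. Write the other propagator as a function of $P\pm q$ in common adapted coordinates. Each of the seven arguments of each vertex is then $q$, or plus or minus one of the seven external momenta, possibly shifted by $\pm q$. For example, in the channel $\rp$ the two vertices are
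\[
F(k_1,k_2,q,P-q;\,P,\,k_1-q,\,q-k_2),\qquad F(q,P-q,k_3,k_4;\,P,\,q-k_3,\,q-k_4).
\]
The other channels differ by signs and by a permutation of the arguments. So (iv) applies for fixed $q$.

By Proposition \ref{limit} we can fix $\Theta$ as in (iii), equal to the identity on the range of all the $W_r/U$. Define
\[
F_0=W_0/U,\qquad F_{r+1}=F_r+U\cB_r(\Theta\circ F_r).
\]
By induction, $F_r=W_r/U$ on the physical configurations. The truncation $\Theta$ prevents a blow-up on the others.

\emph{One pair of atoms.} It contributes $b=\int dq\,C_\omega(q)\Xi_q$, where $\Xi_q$ is the product of $C_{\omega'}(P\pm q)$ and two vertices. A smooth bump with sides $n_i$ has bounded norms $\cN_S$, since the term $h$ is at most $K\prod_i\min(h_i/n_i,n_i/h_i)^{1/2}$. Hence $\cN_n(C_{\omega'})\le K2^{j'}$.

As a function of $q$, $\Delta_h^S\Xi_q$ is supported in a bounded number of translates of the box of $\omega'$. Let $\mathsf v$ be the largest volume of the intersection of such a translate with the box of $\omega$. Then
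\[
|\Delta^S_hb|^2\le K\mathsf v\int dq\,|C_\omega(q)|^2|\Delta_h^S\Xi_q|^2 .
\]
In the three adapted coordinates,
\[
\mathsf v^{1/2}\|C_\omega\|_22^{j'}\le K2^{-d(\omega)-d(\omega')-\frac12\sum_i(\omega_i-\omega'_i)_+}\le K\kappa(\omega,\omega').
\]
The last step uses $\sum\omega_i\ge\sum\omega_i'-K$. So $\cN_n(b)$ is at most $K\kappa(\omega,\omega')$ times the right side of (ii) for the two vertices.

\emph{Conclusion.} Use \eqref{sumk}, (iii) and $\cN_0(\Theta\circ F_r)\le K$. We get
\[
\cN_n(F_{r+1})\le\Big(1+\frac KL\Big)\cN_n(F_r)+\frac KL\big(1+\max_{n'<n}\cN_{n'}(F_r)\big)^n .
\]
This is linear in the highest norm. Since $F_0$ is smooth, induction on $n\le28$ gives $\cN_n(F_r)\le K$ for all $r\le KL$. Multiply by the four cutoffs $f''$, and by $\theta(P^0)$ for the three transfers, which changes nothing on the physical configurations. Then apply (i). Restriction to a coset does not increase the $L^1$ norm of the Fourier transform.
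\end{proof}

\section{Construction of the Model}

We set $\zeta=\zeta'=0$ until Section \ref{sus}, and write $\epsilon_r=U(1+r)\le K/L$.

\subsection{The counter-term and the dressed propagator}

For a kernel $V_m$ and sectors $\underline s=(s_1,\dots,s_m)$, let $V_{m,\underline s}$ be the direct-space kernel of $V_m\prod_i\tilde f_{s_i}(k_i)$. Put
\[
|V_m|_r=\max_{\underline s}\ \|V_{m,\underline s}\|_1\prod_ia_r(s_i).
\]
This is nonincreasing in $r$. By Proposition \ref{wiener}, $|W_r|_r\le KU$.

Let $\vartheta_r=f'\sum_{|s|\ge r-K}\theta_s$, with $K$ so large that $\vartheta_r=1$ on the support of $f\theta_s$ whenever $|s|\ge r$. Our unknowns are the quadratic terms $\delta_r(k)$ generated at each scale, where $r=-1$ stands for the ultraviolet step. They are functions on $\{f''\ne0\}$ with $\delta_r(-k^0,\bk)=\overline{\delta_r(k)}$. For a constant $R$ to be chosen, we require
\begin{equation}\label{ball}
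\|(1+|t|)f''^2\delta_{-1}\|_1\le RU,\qquad|\delta_r|_r\le R2^{-r}\epsilon_r^2,\qquad\big|\,|t|\delta_r\big|_r\le RL^{-2}\quad(r\ge0).
\end{equation}
The factors $|t|$ multiply the direct-space kernels after the cutoffs. These conditions define a compact convex set of finite dimension. From now on $U$ is small depending on $R$. The constants $K$ do not depend on $R$; those written $K_R$ or $O(\cdot)$ may. Define
\[
\tilde\Sigma=\sum_{r\ge-1}\vartheta_r\delta_r,\qquad\nu(\bk)=-{\rm Re}\,\tilde\Sigma(\pi T,\bk),\qquad\Sigma=\tilde\Sigma+\nu,\qquad G_\omega=\frac{C_\omega}{1+fC\Sigma}.
\]

\begin{lemma}\label{dress}
We have $\|\nu\|_1\le K_RU$. Moreover $G_\omega=C_\omega(1+\mu_\omega)$, where $\|(1+2^{-j}|t|)\mu_\omega\|_1\le K_R/L$.
\end{lemma}

\begin{proof}
There are at most $KL^2$ sectors. Hence $\|\nu\|_1\le\|\tilde\Sigma\|_1\le K_R(U+L^2\sum_r2^{-r}\epsilon_r^2)\le K_RU$. For a single sector, \eqref{ball} gives $\|\,|t|\tilde f_s\tilde\Sigma\|_1\le K_R/L$. Now
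\[
\Sigma(k)=\int_{-\beta/2}^{\beta/2}dt\,\tilde\Sigma(t,\bk)\,(e^{ik^0t}-\cos\pi Tt).
\]
Let $\tilde C_\omega$ be $fC$ with an enlarged cutoff of the atom. By Lemma \ref{decay} and $2^jT\le K$, the kernel of $\tilde C_\omega(e^{ik^0t}-\cos\pi Tt)$ has norm at most $K|t|$ in the weighted space of the statement. So $\tilde C_\omega\Sigma$ has norm at most $K_R/L$. That space is a Banach algebra, and the Neumann series gives $\mu_\omega$.
\end{proof}

Thus $G_\omega$ inherits from $C_\omega$ its $L^1$ bound, its Gram bound and \eqref{overlap}. We write $G=\sum_\omega G_\omega$, and use $G_r$ and $G_{r,s}$ for the partial sums.

\subsection{Integration of one scale}

Move $\bar\psi\Sigma\psi$ from the interaction to the measure in \eqref{berezin}. The covariance becomes $G$. Let $e^{\Delta(G)}$ denote convolution with $d\mu_G$. We use Wick-ordered kernels, so the initial potential is $e^{\Delta(G)}(V^{uv}-\bar\psi\Sigma\psi)$. The integration of scale $r$ is the map
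\[
\cT_r(V)=-e^{\Delta(G_{>r})}\log e^{\Delta(G_r)}\exp\big(-e^{-\Delta(G_{\ge r})}V\big)=V+\sum_{n\ge2}\cT^{(n)}_r(V,\dots,V).
\]
The term $\cT_r^{(n)}$ is a sum over graphs with $n$ vertices and no self-contractions. Their lines are $G_r$ or $G_{>r}$, and the lines $G_r$ connect all the vertices.

For a set $\mathcal F$ of at most four sectors, let $w_r^{\mathcal F}$ be $1$ on $\mathcal F$ and $w_r$ elsewhere. For a large constant $h$ put
\[
\|V\|_r=\max_{\mathcal F}\sum_{m\ge2}h^m2^{r(2-m/2)}\max_{s_1}\sum_{s_2,\dots,s_m}\|V_{m,\underline s}\|_1\prod_{i\ge1}a_r(s_i)\prod_{i\ge2}w_r^{\mathcal F}(s_i).
\]
Let $\|V\|_r^\star$ be the same expression with the kernels multiplied by $2^{-r}$ times their time diameter. Conservation of momentum and Lemma \ref{count} give
\begin{equation}\label{compare}
2^r|V_2|_r\le\|V_2\|_r\le K2^r|V_2|_r,\qquad|V_4|_r\le\|V_4\|_r\le K(1+r)|V_4|_r .
\end{equation}
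The weights $w_r^{\mathcal F}$ grow by at most $2^{1/8}$ per step. Hence
\begin{equation}\label{scale}
\|V_m\|_{r+1}\le2^{(15-3m)/8}\|V_m\|_r,\qquad\|V_m\|^\star_{r+1}\le2^{(7-3m)/8}\|V_m\|^\star_r .
\end{equation}
The first factor is less than $1$ for $m\ge6$, and the second for $m\ge4$.

\begin{lemma}\label{step}
If $h$ is large enough, the polynomial $V'=\cT^{(n)}_r(V^1,\dots,V^n)$ satisfies
\[
\|V'\|_{r+1}\le K^n\prod_i\|V^i\|_r,\qquad\|V'\|^\star_{r+1}\le K^n\sum_i\big(\|V^i\|_r+\|V^i\|_r^\star\big)\prod_{i'\ne i}\|V^{i'}\|_r .
\]
Its constant term is at most $\beta|\Lambda|K^nL2^{-2r}\prod_i\|V^i\|_r$.
\end{lemma}

\begin{proof}
Write $\psi=\sum_s\tilde f_s\psi_s$, with independent fields $\psi_s$. Add $s$ to the arguments of the fields, with the measure $w^{\mathcal F}_r$, and multiply $\psi_s$ by $2^{r/2}/(a_rw_r^{\mathcal F})$. Then $2^{-2r}\|V\|_r$ becomes the norm of Proposition \ref{tree}, for each $\mathcal F$.

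The covariance $G_{\ge r}$ lives on the sectors $|s|\ge r$, where $a_r=1$. By Lemmas \ref{decay} and \ref{dress},
\[
\sum_{r'\ge r}\int dk\,|G_{r',s}|\le K(1+|s|-r)2^{-|s|},\qquad\|(1+2^{-r}|t|)G_{r,s}\|_1\le K2^{2r-|s|}.
\]
So the rescaled covariances have $\gamma\le K$, and $G_r$ has $\alpha\le K2^{2r}$.

Apply Proposition \ref{tree} to the integration and, with $n=1$, to the two Wick orderings. By \eqref{scale} the result is needed only with the parameter $2^{-3/8}h$, and we choose $h\ge2^{-3/8}h+3K\gamma$. For the constant term use $\sum_{|s|\ge r}w_r^{\mathcal F}(s)\le KL$.
\end{proof}

Given $(\delta_r)$, we define $V_r=V_{2,r}+V_{4,r}+V_{\ge6,r}$ as follows. The quadratic part is prescribed:
\begin{equation}\label{presc}
V_{2,r}=-\sum_{r'\ge r}\vartheta_{r'}\delta_{r'},\qquad\text{so that}\qquad\|V_{2,r}\|_r\le K_R\epsilon_r^2,\quad\|V_{2,r}\|_r^\star\le K_R/L .
\end{equation}
The other parts of $V_0$ are those of the initial potential, and the other parts of $V_{r+1}$ are those of $\cT_r(V_r)$. Let $\delta'_r$ be the quadratic part of $\cT_r(V_r)-V_r$. Define $\delta'_{-1}$ by writing the quadratic part of the initial potential as $\delta'_{-1}+\nu-\Sigma$.

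\subsection{The four-point function}

\begin{proposition}\label{four}
At all scales,
\[
\|V_r\|_r\le K\epsilon_r,\qquad\|V_{\ge6,r}\|_r\le K_R\epsilon_r^2,\qquad|V_{4,r}-W_r|_r\le K_RL^{-3}\log^3L .
\]
\end{proposition}

\begin{proof}
Put $E_r=V_{4,r}-W_r$. By Proposition \ref{tree}, $E_0$ and $V_{\ge6,0}$ are $O(U^2)$. Assume the bounds up to scale $r$. Then $|V_{4,r'}|_{r'}\le KU$ for $r'\le r$. By Lemma \ref{step} and \eqref{scale},
\[
\|V_{\ge6,r+1}\|_{r+1}\le2^{-3/8}\|V_{\ge6,r}\|_r+K\epsilon_r^2 .
\]
This propagates the second bound. The first follows from the other two, with \eqref{compare} and \eqref{presc}.

Let $T_r$ be the sum over $r'<r$ of the six-leg trees made of two vertices $V_{4,r'}$ and one line $G_{r'}$. The same recursion gives $\|V_{\ge6,r}-T_r\|_r=O(L^{-3})$. By Lemma \ref{step}, up to $O(L^{-4})$ in the norm $|\cdot|_{r+1}$, the increment $V_{4,r+1}-V_{4,r}$ consists of the terms
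\[
V_{4,r}V_{4,r},\qquad V_{2,r}V_{4,r},\qquad T_rV_{4,r},\qquad V_{4,r}V_{4,r}V_{4,r}.
\]
The last two are graphs with three quartic vertices and four lines. We sort the terms by their shape.

\emph{One bubble.} The term $V_{4,r}V_{4,r}$ is $\cB_r(V_{4,r})$ with $G$ in place of $C$. Fix the relative positions inside each vertex and apply \eqref{overlap} and \eqref{sumk}. This shows that the bilinear form of $\cB_r$ has norm at most $KL$ for $|\cdot|_r$. By Lemma \ref{dress}, replacing $G$ by $C$ changes it by $O(1)$. So this term differs from $\cB_r(W_r)$ by at most $K|E_r|_r/L+O(L^{-4})$.

\emph{Insertions on a leg.} These are $V_{2,r}V_{4,r}$ and the graphs with a triple line. A two-leg kernel is joined to $V_{4,r'}$ by one line $G_{r'}$, with $r'\le r$. By \eqref{presc} or Lemma \ref{step}, its norm $|\cdot|_r$ is $O(2^{-r}L^{-2})$. The external sector determines the sector of the line up to $K$ choices. Removing the two weights $a_r$ costs at most $K2^{(r-r')/4}$. The total is
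\[
O(UL^{-2})\sum_{r'\le r}2^{-3(r-r')/4}=O(L^{-4}).
\]

\emph{Two bubbles.} The other graphs have line multiplicities $(2,2,0)$ or $(2,1,1)$. Fix the scales $r_1,\dots,r_4$ of the lines. One vertex has only two internal lines. Integrate over its position with \eqref{overlap}, and then over the relative position of the other two vertices in the same way. By \eqref{sumk} the result is at most $KU^3L^2$.

There is also a spanning tree whose lines have scales $r'\le r$ and $r$, while the two other lines have scales at least $r$. We have $\sum_s\|G_{r_i,s}\|_1\le KL2^{r_i}$ and $\sum_s\|G_{r_i,s}\|_\infty\le KL2^{-r_i}$ in direct space. This gives the second bound $KU^3L^42^{-(\max r_i-\min r_i)}$. The sum of the smaller bound over the three free scales is at most $KU^3L^2\log^3L$.

Altogether,
\[
|E_{r+1}|_{r+1}\le(1+K/L)|E_r|_r+O(L^{-4}\log^3L).
\]
There are at most $KL$ steps, so the third bound follows. For small $U$ it implies $|E_{r+1}|_{r+1}\le U$, which closes the induction.
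\end{proof}

\subsection{The two-point function}

\begin{proof}[Proof of Theorem \ref{thB}(a)]
We show that $(\delta_r)\mapsto(\delta'_r)$ preserves the set \eqref{ball}. Every step commutes with spin rotations, and with the antilinear anti-automorphism $\psi_{k^0,\bk}\leftrightarrow\bar\psi_{-k^0,\bk}$. So $\delta'_r$ is a scalar with the required symmetry. By Proposition \ref{tree}, the norm of $\delta'_{-1}$ is at most $KU+O(U^2)$. By Lemma \ref{step} and Proposition \ref{four}, $|\delta'_r|_r\le K2^{-r}\epsilon_r^2$.

For the time moment, Lemma \ref{step}, \eqref{scale} and \eqref{presc} give
\[
\|V_{\ge4,r+1}\|^\star_{r+1}\le(2^{-5/8}+K/L)\|V_{\ge4,r}\|_r^\star+O(L^{-2}).
\]
Hence $\|V_{\ge4,r}\|^\star_r=O(L^{-2})$. Now bound $\|\delta_r'\|^\star_{r+1}$ by Lemma \ref{step}. The terms without a starred norm are at most $KL^{-2}$. Those with a starred norm are $O(L^{-3})$, with one exception: the second-order term $\|V_{2,r}\|_r^\star\|V_{4,r}\|_r$. But in the corresponding graph both legs of $V_{2,r}$ are contracted, and both external legs belong to $V_{4,r}$. Their distance is at most the diameter of that vertex, so this term can be omitted. Thus $\big|\,|t|\delta_r'\big|_r\le KL^{-2}+O(L^{-3})$.

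Choose $R$ larger than twice these constants $K$. The map is continuous, so by Brouwer's theorem it has a fixed point. At a fixed point, the initial potential is $V_0$ plus the quadratic term $(1-\vartheta_{-1})\delta_{-1}$. Likewise $\cT_r(V_r)$ is $V_{r+1}$ plus the quadratic term $(1-\vartheta_r)\delta_r$. Both statements hold up to constants. These extra terms vanish on the support of the remaining covariance, so they pass unchanged through the later integrations. Hence the $V_r$ describe the exact integral \eqref{berezin}, and
\[
S(k)=G(k)-G(k)^2\sum_r(1-\vartheta_r(k))\delta_r(k)\qquad\text{if }f(k)=1 .
\]
Let $\theta_s(\bk)\ne0$. Only the scales $r>|s|$ contribute, and the sum is $O(L^{-2})\sum_{r>|s|}2^{(r-|s|)/4-r}=O(U2^{-|s|})$. Finally $|C(k)|\le K2^{|s|}$, and $G(k)=C(k)(1+O(1/L))$ by Lemma \ref{dress}.
\end{proof}

\subsection{The susceptibilities}\label{sus}

\begin{proof}[Proof of Theorem \ref{thB}(b)]
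Keep $\nu$ and $\Sigma$ fixed, and differentiate the effective potentials at $\zeta=\zeta'=0$. Let $-O_r$, $-O_r'$ and $O''_r$ be the non-constant parts of the derivatives $\partial_\zeta$, $\partial_{\zeta'}$ and $\partial_\zeta\partial_{\zeta'}$. They conserve momentum modulo $\pi$, so \eqref{compare} applies to them. Initially $O_0=O+O(U)$ and $O_0''=O(1)$.

Put $n_r=|O_{2,r}|_r$ and $n'_r=2^{-r}\|O_{\ge4,r}\|_r$. By Lemma \ref{step} and \eqref{scale},
\[
n_{r+1}\le n_r+\frac KL(n_r+n'_r),\qquad n'_{r+1}\le2^{-5/8}n'_r+\frac KL(n_r+n'_r).
\]
So $n_r\le K$ and $n_r'\le K/L$, and the same holds for $O'_r$. The quantity $2^{-2r}\|O''_r\|_r$ contracts in every degree and has a bounded source. It is therefore bounded.

It follows that $O_{2,r+1}-O_{2,r}$ equals the bubble between $O_{2,r}$ and $V_{4,r}$, up to $O(L^{-2})$. Compare this with \eqref{sflow}, using the bound $KL$ on a bubble, Lemma \ref{dress} and Proposition \ref{four}. Gronwall's inequality gives $|O_{2,r}-J_r|_r=o(1)$, and likewise $|O'_{2,r}-J'_r|_r=o(1)$.

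Now $\beta|\Lambda|\chi_O$ is the mixed derivative of the logarithm of \eqref{berezin}. The ultraviolet step contributes $O(1)$ to $\chi_O$. At scale $r$, the bubble between $O'_{2,r}$ and $O_{2,r}$ contributes $J_r'\Pi_r^\bullet J_r+o(L)$. Every other term contains a factor $V_r$, $O_{\ge4,r}$ or $O'_{\ge4,r}$. By the last statement of Lemma \ref{step}, these add up to $O(1)$. Summing over the scales gives $\chi_O=\chi^{(1)}+o(L^2)$, and Proposition \ref{limit} completes the proof.
\end{proof}

\section{The Leading Instability}

In this section we prove Theorem \ref{thA}. For a function $F$ on $\WW$ let $\cK[F]$ have the kernel $F(y\wedge y')$. Let $D_x=\{y\in\WW:y\le x\}$ and $\gamma[F](x)=\langle F,(1-\cK[F])^{-1}F\rangle_{L^2(D_x)}$.

Take even and odd combinations of the labels $bc$ and $cb$. Then $\cK^\rmm$ splits into copies of $\cK[2-X]$ and $\cK[X]$, and $\cK^\rd$ into copies of $\cK[-2-Z]$ and $\cK[Z]$. The last two equations of \eqref{parquet} become
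\begin{equation}\label{red}
4\sigma=\gamma[2-X]-\gamma[X],\qquad4\rho=\gamma[-2-Z]-\gamma[Z].
\end{equation}
The equations involve only the domains $D_x$, which are smaller than the triangle $\WW_\tau$. We can therefore solve them slightly beyond $\tau_c$, up to $\tau_*=\sqrt{2.28}<1.51$. For $x=(u,v)\in\WW_{\tau_*}$ put
\[
A=|D_x|=uv-\frac{v^2}2=0.38\,\xi,\qquad A'=\frac{v^2}2=0.38\,\xi',\qquad B=2A+4A'.
\]
Then
\begin{equation}\label{poly}
0\le\xi'\le\xi\le1,\qquad\xi+\xi'\le\tfrac32,\qquad B\le\min(2.28\xi,\,1.71).
\end{equation}
All decimal numbers below are exact, or rounded in the safe direction.

\subsection{Two elementary estimates}

\begin{lemma}\label{mom}
Let $c_n=\int_0^1(1-z^2)^ndz$ and $d_n=(n+1)(n+2)(2n+3)$. If $y,y'$ are independent and uniform in $D_x$, then
\[
\EE\,\xi(y)\ge\frac{\xi(x)}4,\qquad\EE\,\xi(y)^n\le\frac{c_n}{n+1}\xi(x)^n,\qquad\EE\,\xi(y\wedge y')^n\le\frac{4+2c_n}{d_n}\xi(x)^n .
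\]
If they are uniform in $\WW_{\tau_*}$, then $\EE\,\xi(y\wedge y')^n\le16c_n/d_n$ and $\EE\,B(y\wedge y')=7\tau_*^2/72$.
\end{lemma}

\begin{proof}
Scale $x$ so that $u=1$, and put $\lambda=2A(x)\in(0,1]$. Uniform points $(u_i,v_i)$ of $D_x$ are given by $1-v_i=\sqrt{1-\lambda\eta_i}$ and $1-u_i=\zeta_i(1-v_i)$, with $\eta_i,\zeta_i$ uniform in $[0,1]$. For one or two points, with $\eta=\min\eta_i$,
\[
\frac{A(\wedge_iy_i)}{A(x)}=\eta\Big(1-\max_i\frac{2\zeta_i\sqrt{1-\lambda\eta_i}}{1+\sqrt{1-\lambda\eta}}\Big).
\]
This increases with $\lambda$. The limit $\lambda\to0$ gives the lower bound. For $\lambda=1$ the ratio is $2uv-v^2$, the point $y$ has density $2$, and $y\wedge y'$ has density $16(u-v)(1-u)+4(1-u)^2$. Integration gives the two upper bounds.

Next scale $\WW_{\tau_*}$ to $\WW_1$, so that $\xi=6A$. The density of $y\wedge y'$ is at most $48(1-u-v)^2$, as one sees by enlarging $\WW_1$ to $\{u,v\ge0,\ u+v\le1\}$. With $z=v/(u+v)$ we have $\xi=(u+v)^2(1-(1-3z)^2)$, and the bound on the moments follows.

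Finally put $w=\frac12-v$ and $z=u-v$. The probability that $y\ge(u,v)$ is $4w^2-2z^2$ for $z\le w$, and $2(2w-z)^2$ for $w\le z\le2w$. The integral of its square is $\EE\,A(y\wedge y')=23/720$. Also $\EE\min(v,v')^2=\int_0^{1/2}2v(1-2v)^4dv=1/60$. Since $B=2A+2v^2$, this gives $7/72$.
\end{proof}

We need the following values.
\[
\begin{array}{c|cccccc}
n&1&2&3&5&6&10\\ \hline
c_n/(n+1)&1/3&.17778&.11429&.06157&.04872&.02457\\
(4+2c_n)/d_n&&.06032&&&.005574&.001496\\
16c_n/d_n&&.1016&&.01083&.0065&.001425
\end{array}
\]

The second estimate is the monotonicity of the operator inverse. On a space of measure $A$, let $\cK=\lambda|1\rangle\langle1|+\cK'$, with $\|\cK'\|\le k<1$ and $\cK<1$. Let $g$ be a real function with mean $\bar g$. Then $\langle\lambda+g,(1-\cK)^{-1}(\lambda+g)\rangle$ is at least
\begin{equation}\label{rank}
\frac{\lambda A\,(\lambda+2\bar g+A\bar g^2/z)}{z-\lambda A}+\frac{\|g\|_2^2}z
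\end{equation}
with $z=1+k$. If $\lambda\le0$, it is at most the same expression with $z=1-k$.

\subsection{Solution of the parquet equations}

\begin{proposition}\label{inv}
The right side of \eqref{parquet} maps the following set of measurable functions on $\WW_{\tau_*}$ into itself:
\begin{align*}
A-0.19\xi^3-0.17\xi^5&\le\sigma\le0.52\xi+1.8\xi^5,\\
-0.13\xi^5&\le\rho\le A-0.05\xi^2(1-\xi)+0.2\xi^5,\\
0.52\xi-0.75\xi^5&\le\varpi\le B-0.067\xi^2(1-\xi)+1.26\xi^5 .
\end{align*}
On this set the resolvents in \eqref{parquet} are uniformly bounded.
\end{proposition}

\begin{proof}
Put $F=1.56\xi+6.3\xi^5$. Since $0.307\xi\le0.117+0.37\xi^3$, the hypotheses imply
\begin{equation}\label{XYZ}
-2.7\xi^5\le X\le B+2\xi^5,\qquad|Y|,|Z|\le F,\qquad Y\ge0.76\xi-0.57\xi^3-0.71\xi^5 .
\end{equation}
Fix $x$. By Lemma \ref{mom}, the mean of $F$ on $D_x$, its squared $L^2$ norm, and the Hilbert--Schmidt norm of $\cK[F]$ are at most
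\[
g_1=0.52\xi+0.388\xi^5,\quad g_2=0.165\xi^3+0.364\xi^7+0.371\xi^{11},\quad g_3=0.146\xi^2+0.069\xi^6 .
\]
In particular $g_2\le0.9\xi^3$ and $g_3\le0.215\xi^2$. In the rest of the proof, $\sigma,\rho,\varpi$ denote the new values at $x$.

\medskip\noindent\emph{The magnetic channel.} We have $|2-X|\le2+2.7\xi^5$. Hence $\|\cK[2-X]\|\le0.76\xi+0.04\xi^6$, and
\[
\sigma\le\frac{\gamma[2-X]}4\le\frac{0.38\xi(1+0.212\xi^5)}{1-0.76\xi-0.04\xi^6}\le0.52\xi+1.8\xi^5 .
\]
To check the last step, clear the denominator. The difference is at least
\[
\xi(1-\xi)\big(0.14-0.2552(\xi+\xi^2+\xi^3)+1.5448\xi^4\big),
\]
and $\xi+\xi^2+\xi^3\le0.532+5.5\xi^4$ by the inequality of the means.

Next, $|X|\le2.28\xi+2\xi^5$. This gives $\bar X\le2A+0.124\xi^5$, $\|X\|_2^2\le0.558\xi^3$ and $\|\cK[X]\|\le k:=0.232\xi^2$. In particular $\gamma[X]\ge0$, as used above. Since $1+k-2A\ge0.472$, \eqref{rank} yields
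\[
\sigma\ge\frac{A(1-\bar X)}{1+k-2A}-\frac{k\|X\|_2^2}{2(1-k^2)}\ge A-0.19\xi^3-0.17\xi^5 .
\]

\medskip\noindent\emph{The density channel.} Apply \eqref{rank} with $\lambda=-2$, $g=-Z$ and $k=g_3$. After subtraction of $\gamma[Z]$, the terms in $\|Z\|_2^2$ contribute to $\rho$ at most $g_2g_3/(2-2g_3^2)\le0.102\xi^5$ in modulus. Also
\[
1+\bar Z-A\bar Z^2/2\ge1-1.07\xi\ge-0.07\xi^4 .
\]
Hence $\rho\ge-0.13\xi^5$. In the other direction,
\[
\rho\le\frac{A(1+g_1)}{1+2A-g_3}+0.102\xi^5\le A-\frac{0.24A\,\xi(1-\xi)}{1.76}+\frac{0.388A\,\xi^5}{1+0.545\xi}+0.102\xi^5,
\]
which implies the stated bound.

\medskip\noindent\emph{The pairing channel.} The domain consists of two copies of $D_x$ and four of $D_{(v,v)}$. Its measure is $B$. Write $\cK^\rp=-|1\rangle\langle1|-\mathcal Y$ and $I^\rp_{bb}=-1-y_b$.

The kernel of $\mathcal Y$ vanishes between equal labels, and is bounded by $F(y\wedge y')$ otherwise. The kernel $A(y\wedge y')=|D_y\cap D_{y'}|$ is positive definite, and hence so is $F(y\wedge y')^2$. Therefore the block of $\mathcal Y$ between two copies has norm at most the geometric mean of their values of $g_3$. Since $\sum_{c\ne c'}z_cz_{c'}\le\frac23(\sum z_c)^2$ for three numbers,
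\[
\|\mathcal Y\|\le k:=\tfrac43\big(g_3(\xi)+2g_3(\xi')\big)\le0.195\xi^2+0.092\xi^6+0.336\xi' .
\]
By convexity on the polygon \eqref{poly}, $k\le0.387$. Thus $(1-k^2)^{-1}\le1.18$.

The function $y_b$ lives on one copy of $D_x$ and three copies of $D_{(v,v)}$. Its support meets that of $y_c$ in two of the latter. By \eqref{XYZ} and Lemma \ref{mom}, $Y\ge0$ where $\xi\le3/4$, and $\int_{D_x}Y\ge0$. So, with $\eta=\int y_b$,
\[
0\le\eta\le Ag_1(\xi)+3A'g_1(\xi')<1,\quad\|y_b\|_2^2\le g_2(\xi)+3g_2(\xi'),\quad0\le\langle y_b,y_c\rangle\le2g_2(\xi').
\]
Now $\varpi$ is the quadratic form of $(1-\cK^\rp)^{-1}$ at $1+\frac12(y_b+y_c)$, minus its value at $\frac12(y_b-y_c)$. The second vector has mean zero. From \eqref{rank} we obtain
\begin{equation}\label{pp}
\frac B{1+B+k}-\mathcal E\le\varpi\le\frac{B+2\eta}{1+B-k}+2.36\,g_2(\xi')+\mathcal E,\qquad\mathcal E=1.18\,k\,\big(g_2(\xi)+3g_2(\xi')\big).
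\end{equation}

At $(\xi,\xi')=(\frac34,\frac34)$ and $(1,\frac12)$, $\mathcal E$ is at most $0.239$ and $0.444$. On the edge between these points each of its two factors lies below its chord, and both chords increase. Hence
\begin{equation}\label{err}
\mathcal E\le0.239+0.82(\xi-\tfrac34)\quad\text{for }\xi\ge\tfrac34 .
\end{equation}
As $\mathcal E$ is a polynomial with positive coefficients and no term of degree below five, it follows that $\mathcal E\le1.01\xi^5$ on the whole polygon.

For the upper bound in \eqref{pp}, use $\xi'\le\min(\xi,\frac34)$. This gives
\begin{align*}
2\eta&\le0.3952\xi^2+0.295\xi^6+1.466\xi'^2,\\
B(B-k)&\ge0.5776\xi^2-0.149\xi^3-0.07\xi^7+3.418\xi'^2,
\end{align*}
and $1+0.47\xi\le1+B-k\le2.71$. Therefore
\[
\frac{B+2\eta}{1+B-k}\le B-0.067\xi^2(1-\xi)+0.25\xi^5-0.71\xi'^2 .
\]
Since $2.36g_2(\xi')\le0.57\xi'^2$, the stated upper bound follows.

For the lower bound, replace $k$ in the first denominator of \eqref{pp} by the larger quantity $0.287\xi^2+0.336\xi'$. The left side is then concave in $\xi'$, so it suffices to check three edges.
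\begin{itemize}
\item If $\xi'=0$, then $\mathcal E\le0.31\xi^5$. We need $0.76/(1+0.76\xi+0.287\xi^2)+0.44\xi^4\ge0.52$. This follows from the monotonicity of the two terms, on the intervals cut by the points $0.5$, $0.58$, $0.65$, $0.73$, $0.85$.
\item If $\xi'=\xi\le\frac34$, the fraction is at least $0.72\xi$, and $\mathcal E\le0.75\xi^5+0.09\xi$.
\item If $\xi'=\frac32-\xi$, the fraction is at least $0.51$. We conclude by \eqref{err} and the tangent bound $0.52\xi-0.75\xi^5\le0.213-0.66(\xi-\frac34)$.\qedhere
\end{itemize}
\end{proof}

\subsection{Proof of Theorem \ref{thA}}

\emph{Existence and uniqueness.} The set in Proposition \ref{inv} is closed, and contains $(\sigma,\rho,\varpi)=(A,0,0.52\xi)$. For two of its elements, let $\Delta(t)$ be the supremum of their difference on $\WW_t$, and let $\Delta'(t)$ be the same for their images. The resolvent identity, with Hilbert--Schmidt norms, gives
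\[
\Delta'(t)^2\le K\int_0^t\Delta(t')^2dt' .
\]
So the Picard iterates converge to a solution on $\WW_{\tau_*}$. It is continuous because $D_x$ varies continuously with $x$. The same inequality gives uniqueness.

\emph{The subcritical channels.} The triangle $\WW_{\tau_*}$ has area $0.57$. On it, \eqref{XYZ} and Lemma \ref{mom} give
\[
\|\cK[X]\|\le0.44,\qquad\|\cK[Z]\|,\ \|\cK[Y]\|\le0.375 .
\]
Since $\cK[-2-Z]\le-\cK[Z]$, this proves the bound on $\cK^\rd$.

Each copy in $\cX^\rp$ is coupled by $\mathcal Y$ to four others. Between the labels $bb$ and $cc$, each of the two points may or may not have the third type $a$. This writes $\mathcal Y$ as a sum of four operators, each of which permutes the six copies. If both points have type $a$, the block is $\cK[Y]$.

If a point $(u,v)$ has another type, the kernel is bounded by $n=F(v,v)=1.17z^2+6.3(\frac34z^2)^5$, where $z=2v/\tau_*$ has density $2(1-z)$ on $[0,1]$. We find $\EE\,n\le0.218$ and $(\EE\,n^2)^{1/2}\le0.374$. If both points have another type, we use the geometric mean of the two bounds. Altogether
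\[
\cK^\rp_{\tau_*}\le\|\mathcal Y\|\le0.375+0.57\,(2\cdot0.374+0.218)<0.93 .
\]
Restriction to $\tau\le\tau_*$ proves (a).

\emph{The spin density wave.} It remains to study $\cK[2-X]=2|1\rangle\langle1|-\cK[X]$ on $\WW_\tau$. Put
\[
m(\tau)=\langle1,(1+\cK[X])^{-1}1\rangle_{L^2(\WW_\tau)} .
\]
Then $\cK[2-X]<1$ if and only if $m<\frac12$, and in that case
\begin{equation}\label{pole}
\tfrac16\langle1,(1-\cK^\rmm_\tau)^{-1}1\rangle=\frac{m(\tau)}{1-2m(\tau)} .
\end{equation}
By \eqref{krein}, $m$ is continuously differentiable, and $m'(\tau)$ is the integral of $((1+\cK[X])^{-1}1)^2$ along $u+v=\tau$. The integrand is continuous and equals $1$ at $v=0$, where $X=0$. So $m'>0$ for $\tau>0$.

On $\WW_{\tau_*}$, Lemma \ref{mom} and \eqref{XYZ} give $\EE\,X(y\wedge y')\le0.22167+2\cdot0.01083<0.2434$. By the Cauchy--Schwarz inequality,
\[
m(\tau_*)\ge\frac{0.57}{1+0.57\cdot0.2434}>\frac12 .
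\]
On the other hand, on $\WW_\tau$ with $\tau\le1.37$,
\[
\|\cK[2-X]\|\le\frac{\tau^2}4\big(2+2.7\sqrt{0.001425}\big)<1 .
\]
So $m=\frac12$ at exactly one point $\tau_c\in(1.37,\tau_*)$, and \eqref{pole} has a simple pole there. This proves (b).\qed

\section{Conclusions and Perspectives}

With the Fermi surface held at van Hove filling, the weakly repulsive honeycomb Hubbard model is described exactly by the parquet equations \eqref{parquet} down to its first instability. That instability is a spin density wave at the three nesting vectors. It is a simple pole in one channel, at which the irreducible vertices are still finite. In the three-patch equations of \cite{NLC}, by contrast, all couplings diverge together and $d$-wave pairing diverges fastest.

Our result does not exclude $d$-wave superconductivity when the nesting is imperfect. This is expected to be the situation after doping, and also without the counter-term, since the self-energy should bend the Fermi surface at order $U^2$. Treating those cases requires sectors adapted to curved Fermi lines. The other main open problem is the region $\tau>\tau_c$, where mean-field theory predicts a non-coplanar magnet with a quantized Hall conductance at low temperature \cite{Li}.

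\end{document}
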